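# Murphy's law for the irreducible components of Springer fibers in type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** The irreducible components of a type A Springer fiber are smooth when the Jordan type has two rows, and they are normal and Cohen–Macaulay when it has two columns. We show that in general they are neither normal nor Cohen–Macaulay, and that their normalizations need not be Cohen–Macaulay. Already with three rows, and already with three columns, every singularity type over $\mathbb Q$ occurs as the intersection of the analytic branches of a single component. Components need not have affine pavings: up to Tate twist, their cohomology contains every simple Hodge structure that occurs in a variety over $\mathbb Q$.

## 1. Introduction

We work over $\mathbb C$. Let $x$ be a nilpotent $n\times n$ matrix of Jordan type $\lambda$, and let $\mathcal B_\lambda$ be the variety of $x$-stable complete flags. A *component* is an irreducible component of $\mathcal B_\lambda$ with its reduced structure. We write $(d^m)$ for the partition with $m$ rows of length $d$.

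### Previous results

Spaltenstein [Sp] showed that $\mathcal B_\lambda$ is paved by affine spaces and has pure dimension $\sum_i\binom{\lambda_i^*}{2}$, where $\lambda^*$ is the conjugate partition. Much less is known about individual components.

* For two rows, the components are iterated $\mathbb P^1$-bundles (Fung [Fu]). Stroppel–Webster [SW] describe them by cup diagrams, and Im–Lai–Wilbert [ILW] describe them inside quiver varieties.
* All components are smooth exactly when $\lambda$ is a hook, $(a,b)$, $(a,b,1)$ or $(2,2,2)$ (Fresse–Melnikov [FM]).
* For two columns, all components are normal and Cohen–Macaulay, with rational singularities (Perrin–Smirnov [PS]).
* The closely related conormal varieties of Schubert varieties are normal in several special families. See Lakshmibai–Singh [LS] and, most recently, Bogdanova–Lee [BL].

The survey [Ty, §3.2] records that beyond these smooth and two-column cases the finer singularities of components were unknown. To my knowledge it has remained open whether all components in type A are normal, whether they are Cohen–Macaulay, and whether they have affine pavings. We answer all three questions negatively.

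### New results

Two analytic germs are *smoothly equivalent* if they become isomorphic after multiplying each by a smooth germ. A *crossing* is a germ of the form
$$(\text{two planes in }\mathbb C^4\text{ meeting only at }0)\times\mathbb C^r .$$
A crossing is not normal. By Hartshorne's connectedness theorem it is not Cohen–Macaulay.

**Theorem A.**
1. If $\lambda$ contains $(5^4)$, $(7^3)$ or $(3^9)$, then some component of $\mathcal B_\lambda$ has a crossing. This component is neither normal nor Cohen–Macaulay.
2. If $\lambda$ contains $(7^5)$, then some component of $\mathcal B_\lambda$ has a normalization that is not Cohen–Macaulay.

These shapes are not claimed to be minimal.

For a reduced germ $(K,y)$, let $I(K,y)$ be the scheme-theoretic intersection of all its analytic branches. Its ideal is the sum of the minimal primes of $\mathcal O^{an}_{K,y}$. The next theorem says that these intersections satisfy Murphy's law in the sense of Vakil [Va], in characteristic zero.

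**Theorem B.** Let $X$ be a scheme of finite type over $\mathbb Q$, and let $p\in X(\mathbb C)$. There are a component $K$ of some $\mathcal B_\lambda$ and a point $y\in K$ such that every branch of $(K,y)$ is smooth and $I(K,y)$ is smoothly equivalent to $(X,p)$. One can take $\lambda$ to be a rectangle with three rows. One can also take it to be a rectangle with three columns, so that $x^3=0$.

Since the branches are smooth, the support of $I(K,y)$ is the locus near $y$ where $K$ has maximal multiplicity. By [Fu] and [PS], the number three is optimal in both statements.

**Theorem C.** Let $X$ be a variety over $\mathbb Q$. Every simple subquotient of the mixed Hodge structure $H^*_c(X(\mathbb C),\mathbb Q)$ is, up to Tate twist, a subquotient of $H^*(K,\mathbb Q)$ for some component $K$ of some $\mathcal B_\lambda$. Moreover, $\mathcal B_{(6^6)}$ has a component with nonzero odd cohomology, and hence with no affine paving.

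**Corollary D.** Up to smooth equivalence, all the singularities in Theorems A and B occur on orbital varieties in $\mathfrak{gl}_n$, and on conormal varieties of Schubert varieties in the complete flag variety of $GL_n$, where $n=|\lambda|$. For every $n\ge20$, both families have members that are neither normal nor Cohen–Macaulay.

### Method

Our method has parallels with two ideas of [ILW]. The first is to describe a component in matrix coordinates, with one local relation for each piece of a planar diagram. The second is to take fixed points of an automorphism, which breaks one component into a union of smaller diagram varieties.

We replace cup diagrams by planar graphs with interior vertices. In suitable coordinates, each such graph produces a component that is locally the conormal variety of a variety of configurations of flags. Theorems A and B then become problems in projective geometry, and taking fixed points gives Theorem C.

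The coordinates use the lattice model of Lusztig [Lu] and Mirković–Vybornov [MV]. The diagrams are related to the web varieties of Fontaine–Kamnitzer–Kuperberg [FKK]. Loci like those of Corollary 3 below appear in Belkale's work on the Horn problem [Be].

We use Mnëv's theorem [Mn] in the following form. For a simple rank 3 matroid $M$ on $\{1,\dots,k\}$, let $R_M\subset(\mathbb P^2)^k$ be the subscheme defined by $\det_J=0$ for the dependent triples $J$ and $\det_J\neq0$ for the other triples.

**Mnëv's theorem** (Lafforgue [La, Théorème I.14]; see also [LV]). *For every affine scheme $X$ of finite type over $\mathbb Q$, there are such a matroid $M$ and an open subscheme $U\subset X\times\mathbb A^N$, surjecting onto $X$, with $R_M\cong PGL_3\times U$.*

Lafforgue states this over $\mathbb Z$ for the quotient by $PGL_3$. A projective frame in the configuration splits off the factor $PGL_3$, and repeated points can be deleted.

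## 2. A chart on rectangular Springer fibers

Let $V=\mathbb C^m$, and let $Fl$ be its complete flag variety. The trace form gives identifications
$$T^*_FFl=\{N\in\operatorname{End}V: NF_i\subset F_{i-1}\text{ for all }i\},\qquad T^*_TGr(r,V)=\operatorname{Hom}(V/T,T)\subset \operatorname{End}V .$$
For an irreducible closed subvariety $D$ of a smooth variety, the *conormal variety* $T^*_D$ is the closure of the conormal bundle of the smooth locus of $D$. Define
$$Z=\{(F^j,N_j)_{j=1}^d\in T^*(Fl^d):\ (t-N_1)(t-N_2)\cdots(t-N_d)=t^d\},$$
with its reduced structure. Here $t$ is an indeterminate.

**Proposition 1.** The variety $Z$ is isomorphic to an open subset of $\mathcal B_{(d^m)}$. In particular it has pure dimension $\dim Fl^d$. The $\mathbb G_m$-action that scales the $N_j$ extends to $\mathcal B_{(d^m)}$.

*Proof.* Let $\Lambda=V[t]$, and let $x$ be multiplication by $t$ on $\Lambda/t^d\Lambda$. Then $\mathcal B_{(d^m)}$ is the variety of chains of $\mathbb C[t]$-submodules
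$$\Lambda=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_{md}=t^d\Lambda$$
with one-dimensional quotients. Let $\mathcal B^\circ$ be the open subset where $\Lambda=\Lambda_{mj}\oplus V[t]_{<j}$ for all $j$.

Given a point of $Z$, put $P_j=(t-N_1)\cdots(t-N_j)$ and $\Lambda_{mj}=P_j\Lambda$. Division by the monic polynomial $P_j$ shows that $\Lambda=\Lambda_{mj}\oplus V[t]_{<j}$. Multiplication by $P_{j-1}$ induces an isomorphism
$$V\cong\Lambda/(t-N_j)\Lambda\cong\Lambda_{m(j-1)}/\Lambda_{mj},\tag{1}$$
under which $N_j$ corresponds to $t$. The flag $F^j$ therefore supplies the intermediate submodules, and we obtain a morphism $Z\to\mathcal B^\circ$.

Conversely, take a point of $\mathcal B^\circ$. For each $v\in V$, the module $\Lambda_{mj}$ contains a unique element of $t^jv+V[t]_{<j}$. These elements define a monic matrix polynomial $P_j$ of degree $j$, depending regularly on the point. Comparing codimensions gives $P_j\Lambda=\Lambda_{mj}$, and $P_d=t^d$.

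Since $P_j\Lambda\subset P_{j-1}\Lambda$, we have $P_j=P_{j-1}Q_j$ for a matrix polynomial $Q_j$. It must have the form $t-N_j$. Then (1) gives an $N_j$-stable flag $F^j$ and shows that $N_j$ is nilpotent. This defines the inverse morphism.

The dimension is $d\binom m2$ by [Sp]. Finally, the substitution $t\mapsto ct$ acts on $\mathcal B_{(d^m)}$, and on $Z$ it sends $(F^j,N_j)$ to $(F^j,c^{-1}N_j)$. ∎

For $m=2$ and odd $i$, the cup relation $F_j=x^{-\delta}F_{i-1}$ of [SW, ILW] says that $\delta$ consecutive factors $t-N_a$ multiply to $t^\delta$.

Call an irreducible closed subvariety $D\subset Fl^d$ *admissible* if $T^*_D\subset Z$. In that case $T^*_D$ is an irreducible component of $Z$, by dimension. Hence **$T^*_D$ is an open subset of a component $K_D$ of $\mathcal B_{(d^m)}$.**

Often $D$ is the preimage of a subvariety $D_0$ of a product of Grassmannians. Then $T^*_D\to T^*_{D_0}$ is smooth and surjective, so the two conormal varieties have the same singularities up to smooth factors.

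## 3. Planar diagrams

A *diagram* is a finite graph embedded in a closed disc, with the following data.

* There are $d$ vertices on the boundary circle, numbered in cyclic order. Each has exactly one edge, which leads to an interior vertex.
* Each boundary vertex $v$ carries the variety $G_v=Fl$. Each interior vertex $v$ carries a Grassmannian $G_v=Gr(r_v,V)$.
* Each edge $e=uv$ carries a smooth, locally closed, $GL(V)$-stable subvariety $Y_e\subset G_u\times G_v$.

The *realization scheme* $R\subset\prod_vG_v$ is the scheme-theoretic intersection of the preimages of the $Y_e$. Let $\pi:R\to Fl^d$ be the projection to the boundary factors.

**Proposition 2.** If $R^\circ\subset R$ is a smooth irreducible open subscheme, then $D=\overline{\pi(R^\circ)}$ is admissible.

*Proof.* By generic smoothness, a general point of $D$ is a smooth point of the form $\pi(r)$, with $r\in R^\circ$ and $d\pi(T_rR)=T_{\pi(r)}D$. Let $(N_1,\dots,N_d)$ be conormal to $D$ there, and extend it by zero at the interior vertices. The resulting covector kills $T_rR$. It is therefore a sum of covectors conormal to the individual $Y_e$.

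Orient the edges. A covector conormal to $Y_e$ kills the infinitesimal action of $GL(V)$, so it has the form $(M_e,-M_e)$ with $M_e\in\operatorname{End}V$. The signed sum of the $M_e$ at a vertex equals $N_j$ at the $j$-th boundary vertex, and equals $0$ at an interior vertex.

If an interior vertex is realized by the subspace $T$, then all the adjacent $M_e$ lie in $\operatorname{Hom}(V/T,T)$. Any product of two of them is zero. Every edge has an interior endpoint, so for an indeterminate $z$ we get
$$(1+zM_e)^{-1}=1-zM_e,\qquad \prod_{e\ni v}(1\pm zM_e)=1\quad(v\text{ interior}).\tag{2}$$
The product may be taken in any order.

Consider a based loop in the disc that avoids the vertices and crosses the edges transversally. Multiply, in order, the factors $(1+zM_e)^{\pm1}$ for the edges it crosses, with signs given by the directions of crossing. A generic homotopy changes this word only by inserting or deleting two mutually inverse factors, or the word of a small loop around an interior vertex. By (2) the product is a homotopy invariant, so it equals $1$.

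A loop running just inside the boundary circle gives $\prod_j(1+zN_j)=1$. Setting $z=-1/t$ gives the equation of $Z$. Since $Z$ is closed, $T^*_D\subset Z$. ∎

**Corollary 3.** Fix $d$ Schubert conditions on $Gr(r,V)$, and let $\Omega_j(F)$ be the Schubert variety defined by the $j$-th condition and a flag $F$. Then
$$D=\{(F^1,\dots,F^d):\Omega_1(F^1)\cap\dots\cap\Omega_d(F^d)\ne\emptyset\}$$
is admissible.

*Proof.* Use the star with one interior vertex. Label the $j$-th edge by the open $GL(V)$-orbit in $\{(T,F):T\in\Omega_j(F)\}$. Each orbit is a fiber bundle over $Gr(r,V)$ with smooth irreducible fibers. Their fiber product $R$ is thus smooth and irreducible. It is dense in the fiber product of the orbit closures, whose image is $D$. ∎

**Lemma 4.** Suppose that the germ of $D$ at $b$ is a union of $s\ge2$ smooth, pairwise transverse hypersurface germs $H_1,\dots,H_s$. Then the branches of $T^*_D$ at $(b,0)$ are the smooth germs $T^*_{H_a}$, and
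$$I(T^*_D,(b,0))\cong H_1\cap\dots\cap H_s$$
scheme-theoretically. If $s=2$, the germ of $T^*_D$ is a crossing.

*Proof.* The description of the branches follows from the definition of $T^*_D$. Choose coordinates $u_i$ with $H_1=\{u_1=0\}$ and $H_2=\{u_2=0\}$, and let $\xi_i$ be the dual fiber coordinates. The first two branches have ideals $(u_1,\ \xi_i:i\ne1)$ and $(u_2,\ \xi_i:i\ne2)$, so they form a crossing. The sum of these ideals contains every $\xi_i$. Hence the intersection of all branches lies scheme-theoretically in the zero section, and $T^*_{H_a}$ meets the zero section in $H_a$. ∎

## 4. Common transversals

Let $m\in\{4,5\}$, $\delta=\dim Gr(2,V)=2(m-2)$ and $d=\delta+1$. Put
$$B=Gr(m-2,V)^d,\qquad R=\{(T,L)\in Gr(2,V)\times B:\ T\cap L_i\neq0\text{ for all }i\}.$$
Let $\pi:R\to B$ be the projection and $D_0=\pi(R)$. By Corollary 3, the preimage of $D_0$ in $Fl^d$ is admissible.

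The variety $R$ is irreducible of dimension $\delta+d(\delta-1)=\dim B-1$. Distinct $T,T'$ define distinct irreducible divisors in $Gr(m-2,V)$. So the triples $(T,T',L)$ with $T\ne T'$ both in $\pi^{-1}(L)$ form a set of dimension at most $2\delta+d(\delta-2)=\dim B-2$. It follows that $\pi$ is birational onto the hypersurface $D_0$.

Let $R^\circ\subset R$ be the smooth open subset where every $T\cap L_i$ is one-dimensional. On $R^\circ$, the conormal line of the $i$-th incidence condition consists of the pairs $(-N,N)$ with $N$ in
$$\nu_i=\operatorname{Hom}\big(V/(T+L_i),\,T\cap L_i\big)\subset\operatorname{Hom}(V/T,T).$$
Therefore the covectors on $B$ that kill the image of $d\pi$ are the tuples
$$(N_i)\in\textstyle\bigoplus_i\nu_i\quad\text{with}\quad\sum_iN_i=0.\tag{3}$$
In particular, $\pi$ is an immersion at a point of $R^\circ$ exactly when the $\nu_i$ span $\operatorname{Hom}(V/T,T)$.

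### 4.1. A crossing in type $(5^4)$

Let $m=4$, so that $D_0$ consists of the 5-tuples of lines in $\mathbb P^3$ with a common transversal. Write $V=T\oplus T'$ with both summands of dimension two. Choose $L_i=\langle v_i,v_i'\rangle$, with $v_i\in T$ and $v'_i\in T'$ nonzero, such that the five tensors $v_i\otimes v_i'$ span $T\otimes T'$.

The Plücker vector of a common transversal is orthogonal to $T\otimes T'\subset\wedge^2V$, so it lies in $\wedge^2T\oplus\wedge^2T'$. It is also decomposable. Thus $T$ and $T'$ are the only transversals.

At $T$, identify $V/T\cong T'\cong T'^*$ using an area form. Then $\nu_i$ is spanned by $v_i\otimes v_i'$, so $\pi$ is an immersion at $(T,L)$. The same holds at $(T',L)$. Since $\pi$ is proper, the germ $(D_0,L)$ is the union of the two resulting smooth hypersurfaces.

By (3), their conormal vectors are tuples of matrices with images in $T$ and in $T'$ respectively. So the hypersurfaces are transverse, and Lemma 4 gives a crossing.

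### 4.2. A normalization that is not Cohen–Macaulay, in type $(7^5)$

Let $m=5$, so that $d=7$ and $\dim B=42$. For fixed $T$, the map $L_i\mapsto\nu_i$ is smooth and surjective onto the Segre threefold
$$\Sigma\subset\mathbb P\operatorname{Hom}(V/T,T)=\mathbb P^5,$$
because it is equivariant for the stabilizer of $T$. Hyperplane sections of $\Sigma$ are surfaces. This gives two dimension counts.

**(a)** The 7-tuples in $\Sigma^7$ lying in some hyperplane form a set of dimension at most $5+14=21-2$. So $\pi|_{R^\circ}$ is an immersion outside a set of dimension at most $39$.

**(b)** The 5-tuples in $\Sigma^5$ annihilated by some rank one $\tau\in\operatorname{Hom}(T,V/T)$ form a set of dimension at most $3+10=15-2$.

Choose $L_1,\dots,L_5$ general. By Kleiman's transversality theorem, their Schubert divisors meet transversally in a smooth curve $E\subset Gr(2,5)$, along which each $T\cap L_i$ is one-dimensional. This linear section is connected and has trivial canonical bundle, so it has genus one.

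The family of all such curves has dimension $31$ over a base of dimension $30$. By (b), for general $L_1,\dots,L_5$ the tangent vector $\tau\in\operatorname{Hom}(T,V/T)$ of $E$ is therefore *injective at every point $T\in E$*.

Put $L^0=(L_1,\dots,L_5,L_1,L_1)$. Then $\pi^{-1}(L^0)=E\subset R^\circ$.

Let $C$ be the space of triples $(T,L,N)$ with $(T,L)\in R^\circ$ and $N$ as in (3). Over the immersion locus, $C$ is a line bundle. Let $\widetilde K\subset Gr(2,V)\times T^*B$ be the closure of this line bundle. It has dimension $42$ and contains $R\times\{0\}$, and over $R^\circ$ it is contained in $C$. The projection $g:\widetilde K\to T^*_{D_0}$ is projective and birational.

**Claim.** At every point $(T,L^0,N)\in\widetilde K$ with $N\ne0$, the variety $\widetilde K$ is smooth and $g$ is quasi-finite.

To prove this, choose $i$ with $N_i=v\otimes\phi\ne0$, where $v\in T$ and $\phi\in(V/T)^*$. Keep $T$ fixed and differentiate $\sum_jN_j$ on the total space of $\bigoplus_j\nu_j$. Varying the $N_j$ within $\nu_j$ gives the hyperplane $\tau^\perp$. Varying the pair $(L_i,N_i)$ gives the tangent space to the cone of rank one maps at $N_i$. This space contains $v\otimes(V/T)^*$, which is not contained in $\tau^\perp$ because $\tau v\ne0$.

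So the differential is surjective, and $C$ is smooth of dimension $41+7-6=42$ at the point. Hence $\widetilde K$ coincides with $C$ there. Moreover, every point of $g^{-1}(L^0,N)$ is a subspace in $E$ containing $v$. Since $\tau v\ne0$, these form a proper closed subset of $E$, which is finite. This proves the claim.

Consider the set of points of $\widetilde K$ with $N\ne0$ at which the conclusion of the claim fails. It is closed in $\{N\neq0\}$ and stable under scaling $N$. Projectivizing shows that its image in $B$ is closed, and this image misses $L^0$. Remove it from $B$, together with $\pi(R\setminus R^\circ)$, and restrict everything to the remaining neighborhood of $L^0$.

Let $Y$ be the normalization of the restricted $T^*_{D_0}$. Let $S$ be the set of points $(L,0)$ such that $\pi$ fails to be an immersion somewhere over $L$. Away from $S$, the map $g$ is finite and birational with smooth source, so it is the normalization. By (a), $\dim S\le39$. Thus $Y$ is smooth outside a set of codimension at least three.

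Choose a projective resolution $\widehat Y\to\widetilde K$. It induces a resolution $f:\widehat Y\to Y$. Suppose that $Y$ is Cohen–Macaulay. The sheaf $\mathcal Q=\omega_Y/f_*\omega_{\widehat Y}$ is supported in codimension at least three. Grauert–Riemenschneider vanishing and Grothendieck duality then give
$$R^1f_*\mathcal O_{\widehat Y}\cong\mathcal Ext^1(f_*\omega_{\widehat Y},\omega_Y)\cong\mathcal Ext^2(\mathcal Q,\omega_Y)=0 .$$
Since $f_*\mathcal O_{\widehat Y}=\mathcal O_Y$, the exponential sequence embeds $R^1f_*\mathbb Z$ in $R^1f_*\mathcal O_{\widehat Y}$. Hence every fiber of $f$ has $H^1(-,\mathbb Z)=0$.

On the other hand, the preimage of $(L^0,0)$ in $\widehat Y$ is a finite disjoint union of fibers of $f$, and it surjects onto $E$. One of these fibers contains a complete curve mapping onto $E$. Pullback then embeds $H^1(E,\mathbb Q)\neq0$ in the cohomology of that fiber. This is a contradiction, so $Y$ is not Cohen–Macaulay.

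Normalization commutes with smooth base change. The corresponding component of $\mathcal B_{(7^5)}$ therefore has a normalization that is not Cohen–Macaulay.

## 5. Three columns

Let $1\le\rho<k$, $m=3k$ and $d=3$. For a triple of flags write
$$A_i=F^i_k,\qquad A_i'=F^i_{2k}\quad(i\in\mathbb Z/3),\qquad W=F^1_{k-\rho}.$$
Let $D\subset Fl^3$ be the set of triples for which some $T\in Gr(3\rho,V)$ satisfies
$$\dim(T\cap A_i)\ge\rho,\qquad\dim(T\cap A'_i)\ge2\rho\qquad(i\in\mathbb Z/3),\tag{4}$$
together with $T\cap W\ne0$. For each flag these conditions define a Schubert variety. So $D$ is admissible by Corollary 3.

**Proposition 5.** Every germ of the union of the Plücker coordinate hypersurfaces in $Gr(k-\rho,k)$ occurs, up to a smooth factor, as an embedded germ of $D\subset Fl^3$.

*Proof.* Work on the open set where $V=A_1\oplus A_2\oplus A_3$ and $A_i\cap A'_j=0$ for $i\ne j$. There $A_i'$ is the direct sum of $A_i$ and the graph of an isomorphism $\varphi_i:A_{i+1}\to A_{i+2}$. All choices of the $\varphi_i$ occur. Restrict further to the nonempty open set where $\Phi=\varphi_2\varphi_1\varphi_3\in GL(A_1)$ has distinct eigenvalues.

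The first inequalities in (4) say that $T=T_1\oplus T_2\oplus T_3$, with $T_i\subset A_i$ of dimension $\rho$. The second inequalities then say that $\varphi_iT_{i+1}=T_{i+2}$. So the solutions of (4) correspond to the $\Phi$-stable subspaces $T_1\subset A_1$ of dimension $\rho$. These are the spans of $\rho$ eigenvectors.

Locally, choose an eigenbasis $e_1,\dots,e_k$ of $\Phi$ depending holomorphically on the subspaces $A_i,A_i'$. Writing $W$ in this basis gives a map to $Gr(k-\rho,k)$. By varying $W$ alone, we see that this map is a submersion and takes any prescribed value.

A triple lies in $D$ exactly when $W$ meets $\langle e_j:j\in J\rangle$ nontrivially for some $J$ of size $\rho$. This is the vanishing of a Plücker coordinate of $W$. ∎

For $\rho=1$ and $k=3$, the hypersurface is the coordinate triangle in $\mathbb P^2$. Lemma 4, applied at a vertex, gives **a crossing in type $(3^9)$**.

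**Proof of Theorem B for three columns.** By Mnëv's theorem, we may replace $(X,p)$ by the germ of $R_M$ at a configuration $(p_1,\dots,p_k)$ of distinct points spanning $\mathbb P^2$.

Let $J$ be a collinear triple. Since the points are distinct, the differential of $\det_J$ has a nonzero component in the $j$-th factor of $(\mathbb P^2)^k$ exactly when $j\in J$. The hypersurfaces $\{\det_J=0\}$ through the configuration are therefore smooth and pairwise transverse. If there are fewer than two of them, then $R_M$ is smooth, and a smooth point of any component proves the theorem. So assume there are at least two.

Consider the space of $3\times k$ matrices of rank three with nonzero columns. It maps smoothly to $(\mathbb P^2)^k$ by taking columns, and to $Gr(k-3,k)$ by taking kernels. The hypersurfaces $\{\det_J=0\}$ and the Plücker hypersurfaces have the same pullbacks. Proposition 5 with $\rho=3$ and Lemma 4 now give the theorem, with $\lambda=(3^{3k})$. ∎

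## 6. Three rows

Let $m=3$. In this section each interior vertex is a point or a line of $\mathbb P^2$, and an edge between interior vertices imposes incidence. Some interior vertices are called *inputs*. Each input is joined to its own boundary vertex, by the condition that it equals the point, or the line, of that flag. We may therefore work over the product $B$ of the projective planes that parametrize the inputs.

### 6.1. A $k$-valued point on a line

For $k\ge2$, define a graph $\Gamma_k$ as follows. Start with the path
$$y_0,\ a_0,\ z_0,\ b_0,\ y_1,\ a_1,\ z_1,\ b_1,\ \dots,\ y_{k-1},\ a_{k-1},\ y_*,$$
in which the $y$'s and $z$'s are points and the $a$'s and $b$'s are lines. The endpoints $y_0$ and $y_*$ are inputs. Add the following vertices:

* an input line $v_i$ adjacent to $z_i$ and an input point $q_i$ adjacent to $b_i$, for $0\le i\le k-2$;
* an input line $h_i$ adjacent to $y_i$, for $1\le i\le k-1$;
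* a point $w$, the *hub*, adjacent to every $a_i$;
* an input line $\ell$ adjacent to $w$.

There are $3k$ inputs. Draw the path horizontally, with the $v_i,q_i,h_i$ above it and with $w$ and $\ell$ below it. This drawing is planar, and the hub and all inputs lie on the outer face.

Call a realization *regular* if $y_i\neq w$ for $1\le i\le k-1$. Starting from $w$, choose the remaining vertices in the order
$$\ell,\ a_0,\ y_0,\ z_0,\ v_0,\ b_0,\ q_0,\ y_1,\ h_1,\ a_1,\ \dots,\ a_{k-1},\ y_* .$$
Each has exactly one earlier neighbor, except that $a_i$ for $i\ge1$ is the line through the distinct points $w$ and $y_i$. Consequently:

$(*)$ *The scheme of regular realizations is obtained from the plane of hubs by repeatedly forming $\mathbb P^1$-bundles and passing to open subsets.*

**Lemma 6.** Let $w_1,\dots,w_k$ be distinct points of a line $\ell$. There is a value $\beta_0$ of the inputs, with this line $\ell$, having the following properties.

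1. Over an analytic neighborhood of $\beta_0$, the realizations of $\Gamma_k$ form exactly $k$ holomorphic sections, all regular.
2. Their hubs $w_i(\beta)$ satisfy $w_i(\beta_0)=w_i$.
3. With $\ell$ held fixed, the map $\beta\mapsto(w_1(\beta),\dots,w_k(\beta))\in\ell^k$ is a submersion at $\beta_0$.

*Proof.* The graph carries out Horner's rule. Choose affine coordinates $(X,Y)$ such that $\ell$ is the line at infinity and no $w_i$ is the vertical direction. For constants $c_0=0,c_1,\dots,c_k$, take
$$y_0=(1,0),\qquad y_*=(0,c_k),\qquad v_i=\{X=0\},\qquad h_i=\{Y=c_i\},$$
and let each $q_i$ be the point at infinity of slope $-1$.

Suppose $w\in\ell$ has slope $-s$. Each successive vertex of the path, up to $a_{k-1}$, is the join or intersection of two distinct objects that are already known. If $y_i=(u_i,c_i)$, then $a_i$ meets $\{X=0\}$ at $(0,c_i+su_i)$. Hence
$$u_0=1,\qquad u_{i+1}=su_i+c_i-c_{i+1}.$$
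The last incidence, $y_*\in a_{k-1}$, becomes
$$s^k+\sum_{i=1}^k(c_{i-1}-c_i)s^{k-i}=0.$$
This is an arbitrary monic polynomial of degree $k$. Choose the $c_i$ so that its roots correspond to $w_1,\dots,w_k$.

Suppose instead that $w$ is the vertical direction. Then $z_i=w$ and $b_i=\ell$ for all $i$. For $i\geq1$, the point $y_i$ is the horizontal direction and $a_i=\ell$. All joins and intersections are again of distinct objects, and the last incidence fails.

By compactness of $\ell$, these joins and intersections remain defined for all inputs near $\beta_0$ and all hubs on the input line. The realizations are thus the zeros of one holomorphic equation on a $\mathbb P^1$-bundle, and over $\beta_0$ this equation has exactly $k$ zeros, all simple. At these zeros the $y_i$ are finite, so $y_i\ne w$. This proves (1) and (2).

Statement (3) holds because the simple roots of a monic polynomial are local coordinates on its space of coefficients. ∎

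Attach one more input line $\ell'$ to the hub of $\Gamma_2$. The resulting diagram has seven inputs. By $(*)$ and Proposition 2, its regular realizations define an admissible variety.

Near the input $\beta=\beta_0$, $\ell'=\ell$, this variety is
$$\{w_1(\beta)\in\ell'\}\cup\{w_2(\beta)\in\ell'\}.$$
Since $w_1\ne w_2$, varying $\ell'$ shows that these two hypersurfaces are smooth and transverse. Lemma 4 gives **a crossing in type $(7^3)$**.

### 6.2. A multivalued point in the plane

Take two copies of $\Gamma_k$, with hubs $w$ and $w'$. Add input points $o,o'$, a line $g$ adjacent to $w$ and $o$, a line $g'$ adjacent to $w'$ and $o'$, and an *output* point $P$ adjacent to $g$ and $g'$. Call this graph $\Pi_k$. It is planar, with $P$ and all inputs on the outer face.

Let $p_1,\dots,p_k\in\mathbb P^2$ be distinct. Choose $o,o'$ general. Project the $p_i$ from $o$ and from $o'$ onto two general lines, and apply Lemma 6 to the two sets of images. Near the resulting input, $\Pi_k$ has exactly $k^2$ realizations. They depend holomorphically on the inputs and are regular on both copies of $\Gamma_k$. Their outputs $P_{ij}$ take the initial values
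$$P_{ij}=\overline{op_i}\cap\overline{o'p_j}.$$
They have two properties.

**(i)** Initially $P_{ii}=p_i$, and the map from inputs to $(P_{11},\dots,P_{kk})\in(\mathbb P^2)^k$ is a submersion. Indeed, the $2k$ hubs move independently by Lemma 6(3), and the two projections are local coordinates away from the line $\overline{oo'}$.

**(ii)** For $i\ne j$, the initial value of $P_{ij}$ is a dominant rational function of $(o,o')$. Indeed, a general point $P$ is obtained by taking $o\in\overline{Pp_i}$ and $o'\in\overline{Pp_j}$. So we can arrange that all these points avoid any given finite set of lines.

Exchanging points and lines gives a dual graph $\Pi_r^\vee$ with an output line $L$. For distinct lines $l_1,\dots,l_r$, its outputs $L_{ab}$ have the dual properties.

### 6.3. Proof of Theorem B for three rows

As before, replace $(X,p)$ by the germ of $R_M$ at $(p_1,\dots,p_k)$. Let $l_1,\dots,l_r$ be all the lines spanned by pairs of these points. In $(\mathbb P^2)^k\times(\mathbb P^{2\vee})^r$, consider the incidence divisors indexed by the pairs $(i,a)$ with $p_i\in l_a$.

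These divisors are smooth, and there are at least two of them. They are pairwise transverse, because the differential of the equation for $(i,a)$ is nonzero in exactly the two factors $i$ and $a$.

Near the given configuration, their scheme-theoretic intersection is isomorphic to $R_M$. Indeed, two distinct marked points on $l_a$ determine $l_a$ scheme-theoretically. The remaining incidences with $l_a$ then generate the ideal of determinants of triples on $l_a$.

Join the output $P$ of $\Pi_k$ to the output $L$ of $\Pi_r^\vee$ by an edge. This gives a planar diagram. Let $R^\circ$ be the open subscheme of realizations that are regular on all four copies of $\Gamma_k$ and $\Gamma_r^\vee$. Build a realization outward from the incident pair $(P,L)$. Outside the four copies, and at their hubs, each new vertex has one earlier neighbor. Together with $(*)$, this shows that $R^\circ$ is smooth and irreducible. By Proposition 2, the closure $D_0\subset B$ of its image pulls back to an admissible subvariety of $Fl^d$.

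Using the dual of (ii), choose the inputs of $\Pi_r^\vee$ so that no $L_{ab}$ with $a\ne b$ passes through any $p_i$. Then choose the inputs of $\Pi_k$ so that no $P_{ij}$ with $i\ne j$ lies on any $L_{ab}$. At this input, the only incidences between outputs are the original incidences $p_i\in l_a$.

All realizations over nearby inputs belong to $R^\circ$. The germ of $D_0$ is therefore
$$\bigcup_{p_i\in l_a}\{P_{ii}\in L_{aa}\}.$$
By (i) and its dual, this is the pullback of the above union of incidence divisors under a submersion. Lemma 4 completes the proof. ∎

## 7. Proofs of Theorem A and Corollary D

Sections 4.1, 4.2, 5 and 6.1 prove Theorem A for the four rectangles themselves. For larger shapes we use the following fact from [FM, §2.2, proof of Theorem 2.1].

*If $\mu$ is obtained from $\lambda$ by adding a box and $K$ is a component of $\mathcal B_\lambda$, then some component of $\mathcal B_\mu$ has a nonempty open subset that is a locally trivial bundle with fiber $K$ over a smooth base.*

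Adding boxes one at a time proves Theorem A. ∎

For Corollary D, let $\mathcal O$ be the orbit of $x$, and let $\mathfrak n$ be the space of strictly upper triangular matrices. The orbital varieties are the irreducible components of $\mathcal O\cap\mathfrak n$. The variety $\{g\in GL_n:g^{-1}xg\in\mathfrak n\}$ is a torsor over $\mathcal B_\lambda$ for the Borel subgroup, and a torsor over $\mathcal O\cap\mathfrak n$ for the centralizer of $x$. Both groups are connected. So components correspond to orbital varieties, with the same singularities up to smooth equivalence. The two torsors also show that $\mathcal O\cap\mathfrak n$ has pure dimension $\binom n2-\dim\mathcal B_\lambda$.

The conormal varieties of Schubert varieties are the irreducible components of
$$\mathcal Y=\{(F,u)\in T^*Fl(\mathbb C^n):u\in\mathfrak n\},$$
and they have dimension $\binom n2$. The part $\mathcal Y_{\mathcal O}$ where $u\in\mathcal O$ is a bundle over $\mathcal O\cap\mathfrak n$ with fiber $\mathcal B_\lambda$ and connected structure group.

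Take the subbundle with fiber $K$ over one orbital variety. It is irreducible of dimension $\binom n2$ and locally closed in $\mathcal Y$. It is therefore open in a component of $\mathcal Y$. Over a smooth point of the orbital variety, it is analytically locally the product of $K$ with a smooth germ. Taking $\lambda\supset(5^4)$ gives the last statement of the corollary. ∎

## 8. Fixed points and cohomology

Cohomology has rational coefficients. A *factor* of a mixed Hodge structure is a simple subquotient, considered up to Tate twist.

**Lemma 7.** Let $\mathbb G_m$ act linearly on a projective variety $Y$. Every factor of $H^i(Y^{\mathbb G_m})$ is a factor of $H^j(Y)$ for some $j\equiv i\pmod 2$.

*Proof.* By the localization theorem, for large $h$ restriction is an isomorphism of mixed Hodge structures
$$H^h_{\mathbb G_m}(Y)\cong\bigoplus_aH^{h-2a}(Y^{\mathbb G_m})(-a).$$
For large $N$, the left side equals $H^h(Y_N)$, where $Y_N=(Y\times(\mathbb C^{N+1}\setminus0))/\mathbb G_m$. The cells of $\mathbb P^N$ stratify the projective variety $Y_N$ by the varieties $Y\times\mathbb A^a$. The long exact sequences for compactly supported cohomology show that each factor of $H^h(Y_N)$ is a factor of some $H^{h-2a}(Y)$. ∎

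Let $\rho\ge2$, and let $\mathcal E$ be a nonempty family of $\rho$-element subsets of $\{1,\dots,k\}$. Put
$$Y_{\mathcal E}=\bigcup_{J\in\mathcal E}\{\det\nolimits_J=0\}\subset(\mathbb P^{\rho-1})^k .$$

**Proposition 8.** Let $d=k+2$ and $m=\rho+|\mathcal E|$. There is a component $K$ of $\mathcal B_{(d^m)}$ such that every factor of $H^i(Y_{\mathcal E})$ is a factor of $H^j(K)$ for some $j\equiv i\pmod2$.

*Proof.* Let $V=V_0\oplus V_1$, where $\dim V_0=\rho$ and $V_1$ has a basis $(e_J)_{J\in\mathcal E}$. Let $\mathbb G_m$ act trivially on $V_0$ and with distinct nonzero weights on the $e_J$. Consider the tuples of subspaces
$$W_i=l_i\oplus\langle e_J:i\notin J\rangle\quad(1\le i\le k),\qquad W_{k+1}=V_0,\qquad W_{k+2}=V_1,$$
where the $l_i$ are hyperplanes of $V_0$. These tuples form a connected component $\mathcal F\cong\mathbb P(V_0^*)^k$ of the fixed locus in a product $B$ of $d$ Grassmannians.

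Let $D_0\subset B$ be the set of tuples for which some two-dimensional subspace $T$ meets every $W_i$ nontrivially. Its preimage $D\subset Fl^d$ is admissible by Corollary 3. Put $K=K_D$.

We claim that $D_0\cap\mathcal F=Y_{\mathcal E}$. For a tuple in $\mathcal F$, the possible $T$ form a projective variety with a $\mathbb G_m$-action. If this variety is nonempty, it has a fixed point. A fixed $T$ that meets both $V_0$ and $V_1$ has the form $\langle v,e_J\rangle$ with $0\ne v\in V_0$. Such a $T$ meets $W_i$ exactly when $i\notin J$ or $v\in l_i$. So a suitable $T$ exists exactly when $\bigcap_{i\in J}l_i\ne0$ for some $J\in\mathcal E$. This proves the claim.

Thus $Y_{\mathcal E}$ is open and closed in $D_0^{\mathbb G_m}$, and Lemma 7 transfers its factors to $H^*(D_0)$. The map $D\to D_0$ is an iterated projective bundle, so $H^*(D_0)$ embeds in $H^*(D)$.

Now use the $\mathbb G_m$-action of Proposition 1, which preserves $K$. Its fixed locus in the open subset $T^*_D\subset K$ is the zero section $D$. Since $D$ is projective, it is open and closed in $K^{\mathbb G_m}$. A second application of Lemma 7 finishes the proof. ∎

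**Proof of Theorem C.** Let $\mathcal C$ be the class of mixed Hodge structures all of whose factors occur in the cohomology of components. It is closed under subquotients, extensions and Tate twists. It is also closed under duals, since these factors are polarizable. Call a variety *good* if its compactly supported cohomology lies in $\mathcal C$. Given a variety, a closed subvariety and the open complement, if two of the three are good then so is the third.

For families $\mathcal A,\mathcal E$ of triples, let $S(\mathcal A,\mathcal E)\subset(\mathbb P^2)^k$ be defined by $\det_J=0$ for $J\in\mathcal A$ and $\det_J\ne0$ for $J\in\mathcal E$. By Proposition 8, every $S(\emptyset,\mathcal E)$ is good. The identity
$$S(\mathcal A\cup\{J\},\mathcal E)=S(\mathcal A,\mathcal E)\setminus S(\mathcal A,\mathcal E\cup\{J\})$$
and induction on $|\mathcal A|$ show that every $S(\mathcal A,\mathcal E)$ is good. In particular, every $R_M$ is good.

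We prove that every variety $X$ over $\mathbb Q$ is good, by induction on dimension. After stratifying, we may assume that $X$ is smooth, affine and irreducible over $\mathbb Q$. Take $U$ and $R_M$ from Mnëv's theorem. The generic fiber of $U\to X$ is a nonempty open subset of an affine space over an infinite field, so it has a rational point. Hence $R_M\to X$ has a section over a dense open subset $X'\subset X$.

The restriction map $H^*(X)\to H^*(X')$ therefore factors through $H^*(R_M)$. Since $R_M$ is smooth and good, Poincaré duality shows that the image of this map lies in $\mathcal C$. Its kernel is a quotient of $H^*_{X\setminus X'}(X)$, which up to twist is dual to $H_c^*(X\setminus X')$. So the kernel lies in $\mathcal C$ by induction. Thus $H^*(X)\in\mathcal C$, and $X$ is good by Poincaré duality.

For the last statement take $\rho=2$, $k=4$ and $\mathcal E=\{12,23,34,41\}$, so that $d=m=6$. Then $Y_{\mathcal E}\subset(\mathbb P^1)^4$ is a union of four copies of $(\mathbb P^1)^3$. Any two meet in a copy of $(\mathbb P^1)^2$, and any three or four meet in the diagonal $\mathbb P^1$.

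The Mayer–Vietoris spectral sequence degenerates at $E_2$ for weight reasons. Its $H^2$-row has terms of dimensions $12,12,4,1$, so this row has Euler characteristic $3$. The kernel of its first differential contains $H^2((\mathbb P^1)^4)$, which has dimension $4$. The row must therefore have cohomology in an odd position, and so $H^{odd}(Y_{\mathcal E})\ne0$.

By Proposition 8, some component of $\mathcal B_{(6^6)}$ has nonzero odd cohomology. A projective variety with an affine paving has none. ∎
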